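\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Meas}{Meas}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\clG}{\mathcal{G}}
\newcommand{\clJ}{\mathcal{J}}
\newcommand{\clM}{\mathcal{M}}
\newcommand{\clN}{\mathcal{N}}
\newcommand{\clP}{\mathcal{P}}
\newcommand{\clS}{\mathcal{S}}
\newcommand{\clT}{\mathcal{T}}
\newcommand{\clU}{\mathcal{U}}
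\newcommand{\clY}{\mathcal{Y}}
\newcommand{\clZ}{\mathcal{Z}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title[Cerf theory with multiplicities]{Cerf theory with multiplicities and counts of closed minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an integer count of closed minimal surfaces of arbitrary genus that is invariant under deformations of the metric, including those along which surfaces collapse onto multiple covers. We classify all such counts when the ambient dimension is $3$ or at least $6$, and give closed formulas in dimension $3$ up to genus $3$. As an application, sufficiently elongated three-dimensional ellipsoids contain arbitrarily many embedded minimal spheres, whether or not they have rotational symmetry. These results extend the degree theory of White and theorems of Haslhofer--Ketover and Bettiol--Piccione.
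\end{abstract}

\maketitle

\section{Introduction}

Mapping degrees were brought into the theory of minimal surfaces by Tomi and Tromba \cite{TT}. White \cite{Wh91} showed that the pairs consisting of a metric and a closed embedded minimal surface form a manifold. He deduced that the number of minimal surfaces $S$, counted with the signs $(-1)^{\ind S}$, does not change with the metric as long as the surfaces stay in a set that is compact in the smooth topology. For surfaces of fixed genus in a $3$--manifold of positive Ricci curvature, this compactness is a theorem of Choi and Schoen \cite{CS}. A recent general form of the theory is given in \cite{Wh26}. For arbitrary metrics, smooth compactness fails even when the area and the genus are bounded, because surfaces can converge to a multiple of another surface. Eftekhary \cite{Ef} found weights that repair the count in the analogous problem for closed geodesics, and Bagherifard \cite{Ba} did so for minimal tori in high codimension. To our knowledge, no invariant count has been available in general genus, where the limits involve branched covers and shrinking necks.

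The same question has a longer history for holomorphic curves. Taubes \cite{Ta} answered it in symplectic $4$--manifolds, and Bai--Swaminathan \cite{BS} answered it for twice a primitive class in a Calabi--Yau $3$--fold. Both arguments analyze the bifurcations one by one. Ionel--Parker \cite{IP} and Pardon \cite{Pa} treated all classes in Calabi--Yau $3$--folds, using Gromov--Witten theory to show that the weights of multiple curves are well defined. There is no such auxiliary theory for minimal surfaces, and a complete list of bifurcations seems out of reach. Already in dimension $3$, the local models would include complete embedded minimal surfaces of finite total curvature, which have not been classified.

Our approach comes from the equivariant Cerf theory that Bai and Zhang \cite{BZ} developed to define $\mathrm{SU}(n)$ Casson invariants. They avoid classifying the generic bifurcations of an invariant function. Instead they deform the function until its Hessian at a given orbit is positive definite, observe that everything created on the way has a smaller stabilizer, and argue by induction. The outcome is that weights can be prescribed freely on the orbits with positive definite Hessian, and that all other weights are then determined \cite[Theorem 1.2]{BZ}. We carry out this scheme for the area functional. Multiplicity takes the place of the stabilizer, and strongly stable surfaces (Definition \ref{def_strong}) take the place of the orbits with positive definite Hessian.

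Let $M$ be a closed manifold of dimension $n$ with a smooth metric $g$. A \emph{minimal surface} $C$ is the image of a non-constant conformal harmonic map from a closed connected Riemann surface. We identify $C$ with its area measure, and write $\chi(C)$ for the Euler characteristic of the domain of its generically injective parametrization. A \emph{minimal cycle} is a non-zero measure $Z=\sum m_iC_i$ with connected support, where the $C_i$ are finitely many distinct minimal surfaces and the $m_i$ are positive integers. It is \emph{regular} if $Z=dC$ with $C$ embedded, and \emph{singular} otherwise. Fix an integer $e\ge0$, and let $\clZ_g$ be the space of minimal cycles such that
\begin{equation}\label{eqn_complexity}
c(Z):=\sum m_i\max\{0,-\chi(C_i)\}\le e,
\end{equation}
with the weak topology of measures. \emph{When $n=3$, we only include the regular cycles.}

A \emph{count} with values in an abelian group assigns an element $\delta(g,K)$ to every metric $g$ and every compact open subset $K\subset\clZ_g$, in a way that is additive in $K$ and invariant under deformations (Definition \ref{def_count}). For example, $K$ may consist of all cycles of mass less than $A$, provided that no cycle has mass exactly $A$. Let $\Lambda$ be the free abelian group on the symbols $\gen{d,C}$, where $d\ge1$ and $C$ is an isotopy class of closed connected embedded surfaces with $c(dC)\le e$.

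\begin{Theorem}\label{thm_main}
Suppose $n=3$ or $n\ge6$. There is a unique count $\deg$ with values in $\Lambda$ such that
$$\deg(g,\{dC\})=\gen{d,C}$$
whenever $dC\in\clZ_g$ and $C$ is embedded and strongly stable. It has the following properties.
\begin{enumerate}
\item If $C\in\clZ_g$ is embedded and non-degenerate, then $\deg(g,\{C\})=(-1)^{\ind C}\gen{1,C}$.
\item Every count with values in an abelian group $A$ is the composition of $\deg$ with a unique homomorphism $\Lambda\to A$.
\end{enumerate}
\end{Theorem}

Thus the coefficients of the symbols $\gen{1,C}$ extend White's degree from sets that are compact in the smooth topology to sets that are compact in the sense of measures. In negative curvature no cut-off on the area is needed.

\begin{Corollary}\label{cor_negative}
Suppose $n=3$ or $n\ge 6$. If $g$ has negative sectional curvature, then $\clZ_g$ is compact, and $\deg(g,\clZ_g)$ only depends on the path component of $g$ in the space of negatively curved metrics.
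\end{Corollary}

In dimension $3$, the correction terms can be moved entirely onto the stable surfaces, and we compute them in low genus. A metric is called \emph{bumpy} if all its embedded minimal surfaces are non-degenerate.

\begin{Theorem}\label{thm_formula}
Suppose $n=3$ and $H_1(M;\bZ/2)=0$. Let $h\ge0$ and $e\ge 2h-2$. There is a $\bZ$--valued count $N_h$ which is given for bumpy metrics by
\begin{equation}\label{eqn_formula}
N_h(g,K)=\sum_{\substack{S\in K\\ \mathrm{genus}(S)=h}}(-1)^{\ind S}\;-\sum_{\substack{dC\in K,\ d\ge2\\ C\ \mathrm{stable}}}F_{d,h}\big(\mathrm{genus}(C)\big),
\end{equation}
where the first sum runs over the cycles of multiplicity one. The integers $F_{d,h}(\gamma)$ do not depend on $M$. They satisfy
$$F_{d,0}(0)=2(-1)^d,\qquad F_{2,1}(0)=-1,$$
and they vanish in all other cases with $\gamma\le1$ or $h<d\gamma$. In particular, $N_2$ and $N_3$ have no correction terms.
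\end{Theorem}

The integer $F_{d,h}(\gamma)$ counts the minimal surfaces of genus $h$ that appear near $dC$ when a surface $C$ of genus $\gamma$ loses its stability. Its non-vanishing gives an existence theorem.

\begin{Theorem}\label{thm_spheres}
Let $g_k$ be metrics on $S^2\times[-1,1]$ that converge smoothly to a product metric, with an arbitrary metric on the first factor. Suppose there are unstable $g_k$--minimal spheres that converge smoothly to $C_0=S^2\times\{0\}$. Then for every $d\ge2$ and all large $k$, there is an embedded $g_k$--minimal sphere $S_k$, such that $S_k\to dC_0$ as measures.

In particular, for all $a_2,a_3,a_4>0$, the number of non-congruent embedded minimal spheres in the ellipsoid $\{\sum_{i=1}^4x_i^2/a_i^2=1\}$ tends to infinity as $a_1\to\infty$.
\end{Theorem}

Yau asked whether all minimal spheres in an ellipsoid are planar. Haslhofer and Ketover \cite{HK} gave a negative answer by constructing spheres with $d=2$. Bettiol and Piccione \cite{BP} obtained all $d$ when two of $a_2,a_3,a_4$ are equal. Theorem \ref{thm_spheres} removes this symmetry assumption. Doublings of large genus, which belong to a different regime, were constructed by Chu and Stern \cite{ChS}.

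Section \ref{sec_cycles} describes the space of minimal cycles and the deformation that makes a surface strongly stable. Section \ref{sec_trans} contains the transversality results. Theorem \ref{thm_main} and Corollary \ref{cor_negative} are proved in Section \ref{sec_degree}, and Theorems \ref{thm_formula} and \ref{thm_spheres} in Section \ref{sec_examples}.

\begin{remark}
We do not classify the counts when $n=4$ or $5$, because surfaces then cross in codimension less than two. A count with Property (1) of Theorem \ref{thm_main} still exists; see Corollary \ref{cor_all_dim}. We also do not determine $F_{d,h}(\gamma)$ when $\gamma\ge2$ and $h\ge d\gamma$.
\end{remark}

Some further ideas in the proofs are borrowed. In \cite{BZ}, the passage to infinite dimensions goes through a Kuranishi reduction, which we do not have near a multiple surface. In its place we use compactly supported cohomology of cycle spaces over finite-dimensional families, following Pardon \cite{Pa}. The limit groups in Section \ref{subsec_cohomology} go back to G\k{e}ba--Granas \cite{GG} and Mukherjea \cite{Mu}. The uniqueness argument is modeled on the cluster decompositions of \cite{IP}. The dimension count for branch points is in the spirit of B\"ohme--Tromba \cite{BT} and Moore \cite{Mo}, and the bifurcation used in Lemma \ref{lem_revolution} was found in \cite{BP}.

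\section{Minimal cycles}\label{sec_cycles}

Unless stated otherwise, $n=3$ or $n\ge6$. Let $\clG$ be the space of smooth metrics on $M$ with the $C^\infty$ topology. Let $\Meas$ be the space of finite positive measures on $M$ with the weak topology; it is locally compact and metrizable. Let $\clZ\subset\clG\times\Meas$ be the union of the spaces $\{g\}\times\clZ_g$.

\subsection{The topology of $\clZ$}
We use three known results.

\begin{enumerate}
\item[(F1)] \cite{GOR} Every minimal surface $C$ is parametrized by a conformal harmonic map $u$ from a closed connected surface, possibly non-orientable, such that $u^{-1}(u(z))=\{z\}$ on an open dense set. Every other conformal harmonic parametrization of $C$ is the composition of $u$ with a branched covering. The branch points of $u$ are isolated, and the tangent planes extend continuously across them. Two distinct minimal surfaces meet in a nowhere dense subset of each.
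\item[(F2)] \cite{SU,Pk,CT} Let $g_k\to g$ in $\clG$, and let $u_k$ be non-constant conformal $g_k$--harmonic maps of bounded area from closed Riemann surfaces of genus $\gamma$. Along a subsequence, their area measures converge to the sum of the area measures of finitely many non-constant conformal $g$--harmonic maps. The domains of these maps are closed Riemann surfaces whose genera add up to at most $\gamma$.
\item[(F3)] \cite{CS,Wh87} Suppose $n=3$ and $g_k\to g$. A sequence of embedded $g_k$--minimal surfaces of bounded area and genus has a subsequence that converges to $dC$ with $C$ embedded. The convergence is smooth, with $d$ sheets, away from finitely many points.
\end{enumerate}

By the monotonicity formula, the area of a minimal surface has a positive lower bound that is locally uniform in $g$, and the supports of a convergent sequence of cycles converge in the Hausdorff distance.

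Let $\clM$ be the space of pairs $(g,C)$ such that $C$ is an embedded $g$--minimal surface, with the $C^\infty$ topology. For $U\subset\clM$, let $dU$ be the set of $(g,dC)\in\clZ$ with $(g,C)\in U$. Let $\clU_d\subset\clZ$ be the set of cycles all of whose multiplicities are at most $d$, so that $\clU_0=\emptyset$.

\begin{Lemma}\label{lem_topology}
The set $\clZ$ is closed in $\clG\times\Meas$. The sets $\clU_d$ and $\clU_{d-1}\cup d\clM$ are open in $\clZ$. The map $(g,dC)\mapsto(g,C)$ is a homeomorphism from $d\clM$ to a union of components of $\clM$.
\end{Lemma}

\begin{proof}
Suppose $(g_k,Z_k)\in\clZ$ converges to $(g,Z)$. Along a subsequence, the number of components of $Z_k$, their multiplicities and their topological types are constant. Apply (F2) to each component, or to its orientation cover. It follows that $Z$ is a linear combination of minimal surfaces. The coefficients are integers by Allard's compactness theorem \cite{Al}, and the support is connected. If $\sum\gamma_a\le\gamma$, then $\sum\max\{0,2\gamma_a-2\}\le\max\{0,2\gamma-2\}$. Together with (F1) and the Riemann--Hurwitz formula, this gives $c(Z)\le e$. When $n=3$, the cycle $Z$ is regular by (F3). Hence $\clZ$ is closed.

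Suppose in addition that $Z_k\ge mC_k$ for a minimal surface $C_k$. A subsequence of $C_k$ converges to a cycle $Z'$ with $Z\ge mZ'$, so $\clU_{m-1}$ is open. If $Z=dC$ is regular and $m=d$, then $Z'=C$. In this case $Z_k-dC_k\to0$, so $Z_k=dC_k$ for large $k$. By Allard's regularity theorem, $C_k$ is embedded and converges smoothly to $C$. This proves the remaining statements.
\end{proof}

An open set $O\subset\Meas$ on which the mass is bounded is \emph{isolating} for $g$ if $\partial O\cap\clZ_g=\emptyset$. By Lemma \ref{lem_topology}, this is an open condition on $g$. The compact open subsets of $\clZ_g$ are exactly the sets $O\cap\clZ_g$ with $O$ isolating.

\begin{Definition}\label{def_count}
A \emph{count} is a function $\delta(g,K)$ with values in an abelian group, defined for $g\in\clG$ and compact open $K\subset\clZ_g$, such that
\begin{enumerate}
\item $\delta(g,K_1\sqcup K_2)=\delta(g,K_1)+\delta(g,K_2)$,
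\item for every $O$, the function $g\mapsto\delta(g,O\cap\clZ_g)$ is locally constant on the set of metrics for which $O$ is isolating.
\end{enumerate}
\end{Definition}

\subsection{Embedded minimal surfaces}\label{subsec_embedded}
We recall the local description of $\clM$ from \cite{Wh91}. Let $(g_0,C_0)\in\clM$, and let $J$ be the space of normal Jacobi fields of $C_0$. For $g$ near $g_0$ and $y\in J$ small, there is a unique small normal section with $J$--component $y$ whose graph is critical for the $g$--area among all such sections. Let $\Phi(g,y)$ be the area of this graph. Then $\clM$ is given near $(g_0,C_0)$ by the equation $\nabla_y\Phi=0$. If $C$ corresponds to a solution $(g,y)$, then $C$ and $\Hess_y\Phi$ have the same nullity, and
\begin{equation}\label{eqn_index}
\ind C=\ind C_0+\ind\Hess_y\Phi .
\end{equation}
For $g=g_0$, the section equals $y+O(|y|^2)$. Therefore, if a function $f$ vanishes to order $l\ge1$ along $C_0$, the derivative of $\Phi$ at $(g_0,y)$ in the direction $\dot g=fg_0$ is
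\begin{equation}\label{eqn_variation}
\frac1{l!}\int_{C_0}\nabla^lf(y,\dots,y)+O(|y|^{l+1}).
\end{equation}
Taking $l=1$ shows that the derivative of $\nabla_y\Phi$ with respect to $g$ is surjective. We call $C_0$ a \emph{fold} if $\dim J=1$ and $\partial_y^3\Phi(g_0,0)\ne0$.

\subsection{Strongly stable surfaces}
The second variation of area of an embedded minimal surface $C$ has the form $\int_C|\nabla^\perp\xi|^2+Q(\xi,\xi)$, where $Q$ is a quadratic form on the normal bundle. The following notion is due to Tsai and Wang \cite{TW}.

\begin{Definition}\label{def_strong}
The surface $C$ is \emph{strongly stable} if $Q$ is positive definite at every point. Let $\clM^+\subset\clM$ be the open set of strongly stable pairs.
\end{Definition}

Let $\beta$ be a smooth function that equals the squared distance to $C$ near $C$. Along the path
\begin{equation}\label{eqn_push}
s\mapsto (e^{s\beta}g,\,C),
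\end{equation}
the surface $C$ stays minimal, its metric and normal connection do not change, and $Q$ is replaced by $Q+2s|\cdot|^2$. On a compact subset of $\clM$, one can choose $\beta$ to depend continuously on $(g,C)$.

\begin{Lemma}\label{lem_strong}
\begin{enumerate}
\item The set $d\clM^+$ is open in $\clZ$ for every $d$.
\item The inclusion $\clM^+\to\clM$ induces an isomorphism on singular homology.
\item The path components of $\clM$ correspond bijectively to the isotopy classes of closed connected embedded surfaces.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (1) follows from a convexity estimate of \cite{TW}, which we recall. Let $\rho$ be half of the squared distance to $C$. At the point $\exp(\nu)$, where $\nu$ is a normal vector of length $r$, split $TM$ into the parallel translates of $TC$ and of the normal space. By the Jacobi equation,
$$\Hess\rho=\begin{pmatrix}B&O(r^2)\\O(r^2)&\mathrm{id}+O(r^2)\end{pmatrix},\qquad B=O(r),\qquad \tr B=Q(\nu,\nu)+O(r^3).$$
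Let $T$ be a $2$--plane at this point, and let $\vartheta$ be the Hilbert--Schmidt norm of its projection to the second summand. Then
$$\tr_T\Hess\rho\ge Q(\nu,\nu)+\vartheta^2-O(r^3+r^2\vartheta+r\vartheta^2).$$
If $C$ is strongly stable, the right-hand side is positive for $0<r\le r_0$, where $r_0$ is locally uniform on $\clM^+$. By the maximum principle, $C$ is the only minimal surface within distance $r_0$ of $C$. Since $C$ is non-degenerate, it persists for nearby metrics, and (1) follows.

For $s\ge0$, the deformation \eqref{eqn_push} preserves $\clM^+$, and for large $s$ it moves a given compact subset of $\clM$ into $\clM^+$. This proves (2).

Finally, let $(g_t,C_t)$ be any path of metrics and embedded surfaces. Multiply $g_t$ by $e^{f_t}$, where $f_t$ vanishes on $C_t$, has the mean curvature vector as its normal gradient, and is chosen to depend linearly on this vector. The result is a path in $\clM$, and the pairs that were already minimal do not change. This proves (3).
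\end{proof}

\section{Transversality}\label{sec_trans}

Let $\clT$ be the space of smooth symmetric $2$--tensors on $M$. Choose linearly independent $e_1,e_2,\ldots\in\clT$ with dense span, and let $L_k$ be the span of the first $k$ of them. Let $E$ be the Banach space of real sequences $a$ with $\sum|a_i|\,\|e_i\|_{C^i}<\infty$. Fix $\bar g\in\clG$, write $g(a)=\bar g+\sum a_ie_i$, and let $\clP\subset E$ be the open set on which $g(a)$ is a metric.

\begin{Definition}\label{def_codim}
A subset $X\subset\clZ$ has \emph{codimension at least two} if the set $\{(a,Z)\mid (g(a),Z)\in X\}$ is covered by the images of countably many maps $(\pi,\zeta):\clY\to\clP\times\Meas$ of the following kind. The space $\clY$ is a separable Banach manifold, $\pi$ is a smooth Fredholm map of index at most $-2$, and $\int f\,d\zeta$ is a smooth function on $\clY$ for every $f\in C^\infty(M)$.
\end{Definition}

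\subsection{Degenerate surfaces and singular cycles}

\begin{Lemma}\label{lem_degenerate}
The set of regular cycles $dC$ such that $C$ is degenerate and is not a fold has codimension at least two.
\end{Lemma}

\begin{proof}
It suffices to treat the pairs of a fixed nullity near one such pair $(g_0,C_0)$. If the nullity is $1$, they satisfy $\partial_y\Phi=\partial_y^2\Phi=\partial^3_y\Phi=0$. These equations have independent differentials, by \eqref{eqn_variation} with $l=1,2,3$ and the density of $\bigcup L_k$.

If the nullity is at least $2$, choose independent $\xi_1,\xi_2\in J$. The pairs in question satisfy
$$\nabla_y\Phi=0,\qquad\Hess_y\Phi(\xi_1,\xi_1)=\Hess_y\Phi(\xi_1,\xi_2)=0.$$
The symmetric products $\xi_1\odot\xi_1$ and $\xi_1\odot\xi_2$ are linearly independent by unique continuation. Hence \eqref{eqn_variation} with $l=1,2$ shows that these equations also have independent differentials.
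\end{proof}

\begin{Lemma}\label{lem_singular}
If $n\ge6$, the set of singular cycles has codimension at least two.
\end{Lemma}

\begin{proof}
Let $Z$ be a singular cycle for $g=g(a)$. Parametrize its components as in (F1) by a single map $u:(S,j)\to M$, where $j$ is a conformal structure and $S$ may be disconnected. Let $z_1,\dots,z_r$ be the branch points, let $b_i\ge1$ be the order of vanishing of $du$ at $z_i$, and let $b=\sum b_i$. If $r=0$, then $u$ is not injective, and we mark instead two distinct points $z_1,z_2$ with $u(z_1)=u(z_2)$. By second countability, it suffices to cover the solutions $(a',j',u',z_i')$ that are close to this one and have the same discrete data.

\medskip
\textbf{Step 1.} We write down equations for these solutions. Let $\Aut$ be the identity component of the conformal group of $(S,j)$, and let $p$ be its dimension. Let $\clJ$ be a Teichm\"uller slice through $j$ that is fixed by $\Aut$. After a reparametrization we have $j'\in\clJ$ and $u'=\exp_u\xi$, and the following conditions hold.
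\begin{enumerate}
\item[(i)] The pair $(j',u')$ is a critical point of the energy $\mathcal E$ defined by $g(a')$.
\item[(ii)] The section $\xi$ is $L^2$--orthogonal to $du(\mathrm{Lie}\Aut)$.
\item[(iii)] If $r=0$, then $u'(z_1')=u'(z_2')$. If $r>0$, then $\partial_z^l(u')^\perp(z_i')=0$ for $1\le l\le b_i$ and all $i$.
\end{enumerate}
In (iii), $z$ is a fixed $j$--conformal coordinate centered at $z_i$. We use normal coordinates at $u(z_i)$ whose first two axes span the limiting tangent plane, and $(u')^\perp$ denotes the last $n-2$ components. After a Lyapunov--Schmidt reduction of the harmonic map equation, $u'$ ranges over a smooth family of smooth maps, so all these equations are smooth.

For a fixed metric, the system is Fredholm. Its index is $4-n-p$ if $r=0$, and $2r-2(n-2)b-p$ if $r>0$. We will show that when the metric is allowed to vary, the cokernel of the linearization has dimension at most $p+2b$. Projecting the equations to the image of the linearization then places the solutions on a manifold $\clY$ whose projection to $\clP$ has index at most $4-n$ or $2r-2(n-3)b$ respectively. Both numbers are at most $-2$. We take $\zeta$ to be the push-forward of the energy density, weighted by the multiplicities.

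\medskip
\textbf{Step 2.} An element of the cokernel consists of a distributional section $\eta$ of $u^*TM$, a vector $\iota\in T_j\clJ$, and multipliers for (ii) and (iii). The section $\eta$ solves the Jacobi equation of the harmonic map $u$, with a source that is the sum of a smooth section and the point distributions given by (iii). In particular, $\eta$ is smooth away from the marked points.

By the density of $\bigcup L_k$, the cokernel annihilates every smooth variation of the metric. Take $\dot g=fg$, where $f$ vanishes on $u(S)$ and is supported near a point at which $u(S)$ is a single embedded sheet. This gives $\int df(\eta)\,|du|^2=0$. Such points are dense by (F1), so $\eta$ is tangent to the surface away from the marked points.

Suppose a multiplier for (iii) is non-zero. If $r=0$, it is a vector $v$, and varying $z_1'$ shows that $v$ is normal to the sheet through $z_1$. The leading term of $\eta$ at $z_1$ is then a non-zero multiple of $v\log|z|$. If $r>0$, then at some $z_i$ we have $\eta=\mathrm{Re}(vz^{-l})+o(|z|^{-l})$, where $l\ge1$ and $v$ is a non-zero complex normal vector. Both cases contradict the fact that $\eta$ is tangent. Hence these multipliers vanish and $\eta$ is smooth. Testing against $du(\mathrm{Lie}\Aut)$, which lies in the kernel of $\Hess\mathcal E$, shows that the multipliers for (ii) vanish as well. So $(\iota,\eta)\in\ker\Hess\mathcal E$.

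\medskip
\textbf{Step 3.} Write $\eta=du(X)$ away from the branch points. If $X'$ is a vector field supported away from the branch points, then $(\mathcal L_{X'}j,du(X'))$ is an infinitesimal reparametrization. Therefore $\Hess\mathcal E$ takes the same value on $(\iota,du(X'))$ as on $(\iota-\mathcal L_{X'}j,0)$, namely a positive constant times $\int|\iota-\mathcal L_{X'}j|^2|du|^2$ (compare \cite{EM}). Using logarithmic cut-off functions, we approximate $\eta$ in $L^2_1$ by such sections $du(X')$. It follows that $\mathcal L_Xj=\iota$ away from the branch points.

Near $z_i$, this says that $\bar\partial X$ extends smoothly. Since $X=O(|z|^{-b_i})$, the field $X$ is the sum of a smooth field and a polar part of order at most $b_i$. The polar parts lie in a space of real dimension $2b$. If they vanish, then $X$ is smooth. In that case $\iota=0$ because $\clJ$ is a slice, and $X\in\mathrm{Lie}\Aut$. Hence the cokernel has dimension at most $p+2b$.
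\end{proof}

\subsection{Generic slices}
For $g_*\in\clG$, let $P_k=(g_*+L_k)\cap\clG$. This is a convex open subset of $\bR^k$, with coordinates $t_1,\dots,t_k$. If $X$ is a space with a map to $\clG$, we write $X_k$ for the preimage of $P_k$. Dimension will mean covering dimension, for which we refer to \cite{HW}.

\begin{Proposition}\label{prop_slices}
One can choose $g_*$ such that the following holds for all $k$.
\begin{enumerate}
\item $\clM_k$ is a smooth $k$--manifold, cut out transversely by the equations $\nabla_y\Phi=0$.
\item Let $X$ be the union of the sets in Lemmas \ref{lem_degenerate} and \ref{lem_singular}. Then $X_k$ and its image in $P_k$ have dimension at most $k-2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By Section \ref{subsec_embedded}, the pull-back of $\clM$ to $\clP$ is a Banach manifold whose projection is Fredholm of index $0$. Compose this projection, and the maps $\pi$ from the two lemmas, with the quotient maps $E\to E/\bR^k$. By the Sard--Smale theorem, some $a_*\in\clP$ gives a regular value of all the compositions. Let $g_*=g(a_*)$. Then (1) holds.

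Embed $\Meas$ in $\bR^\infty$ by integrating a dense sequence of smooth functions. Then $X_k$ is covered by countably many compact sets, each of which is the image of a compact subset of a manifold of dimension at most $k-2$ under a map with smooth coordinates. The projections of such a set to finitely many coordinates have Hausdorff dimension, and hence dimension, at most $k-2$. The set is the inverse limit of these projections, so it has dimension at most $k-2$. Part (2) follows from the countable sum theorem.
\end{proof}

We fix such a metric $g_*$ from now on.

\section{Cerf theory with multiplicities}\label{sec_degree}

\subsection{Cohomology of finite codimension}\label{subsec_cohomology}
Let $H_c^*$ denote \v Cech cohomology with compact supports and integer coefficients. Suppose $X$ is a locally closed subset of $\clZ$, $\clM$ or $\clG$, so that every $X_k$ is locally compact. Since $X_k$ is closed in $X_{k+1}\cap\{t_{k+1}\ge0\}$, the connecting homomorphism and extension by zero give a map
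\begin{equation}\label{eqn_stab}
H_c^{j}(X_k)\to H_c^{j+1}(X_{k+1}\cap\{t_{k+1}>0\})\to H_c^{j+1}(X_{k+1}).
\end{equation}

\begin{Definition}
Let $\sfH_i(X)$ be the direct limit of the groups $H_c^{k-i}(X_k)$ under the maps \eqref{eqn_stab}.
\end{Definition}

The maps \eqref{eqn_stab} commute with extension by zero and with pull-back by proper maps over $\clG$. They commute up to sign with connecting homomorphisms. Since direct limits are exact, every open subset $U\subset X$ gives an exact sequence
\begin{equation}\label{eqn_les}
\cdots\to\sfH_{i+1}(X-U)\to\sfH_i(U)\to\sfH_i(X)\to\sfH_i(X-U)\to\cdots.
\end{equation}
Moreover, $\sfH_i$ commutes with increasing unions of open sets.

\begin{Lemma}\label{lem_duality}
For open subsets $U$ of $\clG$ or $\clM$, there are isomorphisms $\sfH_i(U)\cong H_i(U)$ that are natural under inclusions. Suppose $U\subset\clM$ consists of non-degenerate surfaces of index $m$ and projects homeomorphically onto a convex open set $\clN\subset\clG$. Then the pull-back $\sfH_0(\clN)\to\sfH_0(U)$ is multiplication by $(-1)^m$.
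\end{Lemma}

\begin{proof}
We give the argument for $\clM$; the case of $\clG$ is simpler. We first show that
\begin{equation}\label{eqn_approx}
\varinjlim H_i(U_k)\to H_i(U)
\end{equation}
is an isomorphism. Given a point of $\clM$, choose $l$ such that the derivative of $\nabla_y\Phi$ at this point is surjective on $L_l$, and let $\clT'$ be a closed complement of $L_l$ in $\clT$. By the implicit function theorem with parameters, a neighborhood of the point is homeomorphic to an open subset of $\clT'\times\bR^l$, where the first coordinate is the $\clT'$--component of $g-g_*$. For $k\ge l$, this chart identifies $\clM_k$ with $(\clT'\cap L_k)\times\bR^l$, and the union of these subspaces is dense. Hence \eqref{eqn_approx} is an isomorphism if $U$ is convex in a chart. Both sides of \eqref{eqn_approx} have Mayer--Vietoris sequences and commute with directed unions. So the statement extends first to all open subsets of a chart, and then to all open sets.

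Next we orient $\clM_k$. Near $(g_0,C_0)$, orient it as the zero set of $\nabla_y\Phi$ in $P_k\times J$, with the convention that the projection to $P_k$ has the sign of $\det\Hess_y\Phi$ at non-degenerate points. Multiply this orientation by $(-1)^{\ind C_0}$. By \eqref{eqn_index}, the projection now has sign $(-1)^{\ind C}$ at every non-degenerate $C$. These local orientations are compatible with the co-orientation of $\clM_k$ in $\clM_{k+1}$ given by $t_{k+1}$. To compare two of them, we may therefore take $k$ large and work on a convex set $U$ in a chart. Non-degenerate pairs are open and dense in $\clM$ by \eqref{eqn_push}, so the connected manifold $U_k$ contains one, and the two orientations agree.

Poincar\'e duality now identifies $H_c^{k-i}(U_k)$ with $H_i(U_k)$. Up to a universal sign, which we absorb into the identifications, it takes \eqref{eqn_stab} to the map induced by inclusion. Both statements follow.
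\end{proof}

The next result is the counterpart of the structure theorem of \cite{BZ} for total indices modulo bifurcations. By Lemma \ref{lem_strong}, the set $\clS=\bigsqcup_{d\ge1}d\clM^+$ is open in $\clZ$. By the same lemma and Lemma \ref{lem_duality}, we have $\sfH_0(\clS)=\Lambda$.

\begin{Theorem}\label{thm_free}
The map $\Lambda=\sfH_0(\clS)\to\sfH_0(\clZ)$ is an isomorphism.
\end{Theorem}

\begin{proof}
Call a locally closed set \emph{negligible} if its groups $\sfH_0$ and $\sfH_1$ vanish. By \eqref{eqn_les}, it suffices to show that $\clZ-\clS$ is negligible. This space is the increasing union of the open subsets $\clU_d-\clS$, and we show by induction on $d$ that they are negligible. By Lemma \ref{lem_topology}, we have open inclusions
$$\clU_{d-1}-\clS\ \subset\ (\clU_{d-1}\cup d\clM)-\clS\ \subset\ \clU_d-\clS .$$
The first difference is $d\clM-d\clM^+$. By Lemma \ref{lem_duality} and Part (2) of Lemma \ref{lem_strong}, the maps $\sfH_i(d\clM^+)\to\sfH_i(d\clM)$ are isomorphisms for all $i$, so this difference is negligible. The second difference $X$ consists of singular cycles. By Proposition \ref{prop_slices}, $H_c^j(X_k)=0$ for $j\ge k-1$, so $X$ is negligible too. Two applications of \eqref{eqn_les} complete the induction.
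\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}
We first construct $\deg$. Write $K=O\cap\clZ_g$, and let $\clN$ be a convex open neighborhood of $g$ on which $O$ is isolating. The projection from $\clZ\cap(\clN\times O)$ to $\clN$ is proper. Define $\deg(g,K)$ to be the image of $1$ under
$$\bZ=\sfH_0(\clN)\to\sfH_0\big(\clZ\cap(\clN\times O)\big)\to\sfH_0(\clZ)\cong\Lambda .$$
This element does not change when $\clN$ is shrunk, and two choices of $O$ give the same subset of $\clZ$ over a sufficiently small $\clN$. Hence $\deg$ is well defined. It is additive, and it is deformation invariant because the same $\clN$ serves for all of its points.

Suppose $U\subset\clM$ is open, $dU$ is open in $\clZ$, and $(g,dC)\in dU$ with $C$ non-degenerate. By Lemma \ref{lem_duality},
\begin{equation}\label{eqn_point}
\deg(g,\{dC\})=(-1)^{\ind C}\cdot\big(\text{the image in $\sfH_0(\clZ)$ of the point class of $(g,dC)$}\big),
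\end{equation}
where the point class is taken in $H_0(dU)\cong\sfH_0(dU)$. Taking $U=\clM^+$ gives the normalization in the theorem. Taking $U=\clM$ and $d=1$ gives Property (1).

Now let $\delta$ be any count. By Lemma \ref{lem_strong}, the value $\delta(g,\{dC\})$ for strongly stable $C$ only depends on $\gen{d,C}$, and every generator of $\Lambda$ occurs. These values define a homomorphism $\varphi$ on $\Lambda$. Applying the next lemma to $\delta-\varphi\circ\deg$ proves Property (2) and the uniqueness of $\deg$.

\begin{Lemma}
If a count $\delta$ vanishes on $\{dC\}$ for all $d$ and all strongly stable $C$, then $\delta=0$.
\end{Lemma}

\begin{proof}
We show by induction on $d$ that $\delta(g,K)=0$ for all $K\subset\clU_d$. The case $d=0$ is trivial.

Call a metric $g$ \emph{good} if every cycle in $\clZ_g$ is a multiple of an embedded surface that is non-degenerate or a fold. Such surfaces are isolated in the fiber $\clM_g$, so $\clZ_g$ is countable. Being locally compact and metrizable, it has a basis of compact open sets. For good $g$ and regular $dC\in\clZ_g$, choose a compact open neighborhood $K$ of $dC$ whose other points lie in $\clU_{d-1}$, and let $w(g,C)=\delta(g,K)$. By the induction hypothesis, this does not depend on $K$. By additivity and deformation invariance,
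\begin{equation}\label{eqn_cluster}
w(g,C)=\sum_{C'\text{ near }C}w(g',C')
\end{equation}
for all good $g'$ near $g$. Good metrics are dense in every $P_k$, so it suffices to prove that $w=0$ over $\bigcup P_k$.

Let $\Sigma=(d\clM)_k$, with $k\ge2$, and let $\Sigma^\circ\subset\Sigma$ be the set of points over good metrics. By Proposition \ref{prop_slices}, the map $\Sigma\to P_k$ is locally a diffeomorphism or a fold map outside a closed set of dimension at most $k-2$. The metrics in $P_k$ that are not good also form a set of dimension at most $k-2$. By the countable sum theorem, $\dim(\Sigma-\Sigma^\circ)\le k-2$. Therefore $\Sigma^\circ$ meets every connected open subset of $\Sigma$ in a connected dense set.

By \eqref{eqn_cluster}, the function $(-1)^{\ind C}w(g,C)$ is locally constant at the non-degenerate points of $\Sigma^\circ$. So it takes a single value on each component of the non-degenerate part of $\Sigma$. At a fold in $\Sigma^\circ$, apply \eqref{eqn_cluster} on both sides. On one side the sum is empty, so $w=0$ at the fold. On the other side there are two surfaces whose indices differ by one, so the values on the two adjacent sheets agree. Thus $(-1)^{\ind C}w$ extends from the non-degenerate points to a locally constant function on $\Sigma^\circ$, and it takes a single value on each component of $\Sigma$.

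By Lemma \ref{lem_strong} and \eqref{eqn_approx}, the component of a given point contains strongly stable surfaces once $k$ is large enough. Hence $w=0$.
\end{proof}

\subsection{Negative curvature and other dimensions}

\begin{proof}[Proof of Corollary \ref{cor_negative}]
Suppose the sectional curvature is at most $-\kappa<0$. The Gauss equation and the Gauss--Bonnet formula for branched immersions give $\kappa\Area(C)\le-2\pi\chi(C)$ for every minimal surface $C$. By \eqref{eqn_complexity}, every cycle in $\clZ_g$ has mass at most $2\pi e/\kappa$. Along a compact path of negatively curved metrics, a single isolating set therefore contains all the cycles.
\end{proof}

\begin{Corollary}\label{cor_all_dim}
Let $n\ge3$ be arbitrary, and include the singular cycles in $\clZ_g$. There is a count with values in the free abelian group on the homotopy classes of closed connected surfaces in $M$, whose value on a non-degenerate embedded surface $C$ is $(-1)^{\ind C}$ times the class of $C$.
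\end{Corollary}

\begin{proof}
Let $\rho\ge0$ be a smooth function on $S^4$ that equals the squared distance to a point $o$ near $o$. Give $M\times S^4$ the metric $g'=(1+\rho)g+g_{S^4}$. The Hessian of $\rho$ is positive definite on a punctured neighborhood of $M\times\{o\}$. By the maximum principle, $\clZ_g$ is an open and closed subset of $\clZ_{g'}$. The second variation is positive definite in the new directions, so indices and nullities are unchanged. Now apply Theorem \ref{thm_main} to $M\times S^4$. Send $\gen{1,C}$ to the homotopy class of the projection of $C$ to $M$, and send the other generators to zero.
\end{proof}

\section{Computations and examples}\label{sec_examples}

In this section $n=3$ and $H_1(M;\bZ/2)=0$, so all closed embedded surfaces are orientable and two-sided. If $Y$ is a compact open subset of $\clM_g$, we write $\#Y$ for its degree in the sense of White. It is the sum of $(-1)^{\ind S}$ over the minimal surfaces $S$ near $Y$ for a nearby bumpy metric.

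\subsection{Wall-crossing in dimension three}
Let $\clM^s$ and $\clM^u$ be the open subsets of $\clM$ on which the first eigenvalue of the second variation is positive and negative respectively.

\begin{Lemma}\label{lem_isolated}
The sets $d\clM^s$ and $d\clM^u$ are open in $\clZ$.
\end{Lemma}

\begin{proof}
This is standard. For $(g,C)\in\clM^s$, the graphs of the small multiples of the first eigenfunction foliate a neighborhood of $C$, and their mean curvature vectors point towards $C$. By the maximum principle, this neighborhood contains no other minimal surface, and its size is locally uniform.

Suppose next that embedded surfaces converge to $C$ with multiplicity at least two, as in (F3). By the Harnack inequality, the normalized difference of the two outer sheets converges to a positive Jacobi field on the complement of a finite set. Points have zero capacity, so $C$ is stable. Hence all the cycles near a point of $d\clM^u$ lie in $d\clM^u$.
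\end{proof}

Using \eqref{eqn_push}, a path in $\clM$ with both ends in $\clM^s$, or with both ends in $\clM^u$, can be pushed into that set. By \eqref{eqn_point}, there are therefore elements $W(d,C)\in\Lambda$, depending only on $d$ and the isotopy class of $C$, such that for non-degenerate $C$,
\begin{equation}\label{eqn_W}
\deg(g,\{dC\})=\begin{cases}\gen{d,C}&\text{if $C$ is stable},\\(-1)^{\ind C}\,W(d,C)&\text{if $C$ is unstable}.\end{cases}
\end{equation}
We have $W(1,C)=\gen{1,C}$.

To compare the two cases for $d\ge2$, choose a metric $g_0$ that equals a product $q+dt^2$ on a tubular neighborhood $C_0\times[-1,1]$ of a surface $C_0$ with $c(dC_0)\le e$. Let $O$ be a small neighborhood of $dC_0$ in $\Meas$. We may assume that $\overline O$ contains no other multiple of $C_0$, and that for metrics near $g_0$ all the cycles in $\overline O$ are supported in $\{|t|<1\}$. For $(g,C)\in\clM^u$ near $(g_0,C_0)$, define
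$$Y(g,C)=\{Z\in O\cap\clZ_g\mid Z\ne dC,\text{ and the support of $Z$ meets $C$}\}.$$
Let $Y_h(g,C)$ be the subset of cycles of multiplicity one and genus $h$.

\begin{Proposition}\label{prop_wall}
The following holds for $(g,C)\in\clM^u$ sufficiently close to $(g_0,C_0)$.
\begin{enumerate}
\item $Y(g,C)$ is a compact open subset of $\clZ_g$. Its elements have the form $mS$ with $m<d$ and $S$ unstable, and they converge to $dC_0$ as $(g,C)\to(g_0,C_0)$.
\item $W(d,C)=\gen{d,C}+\deg\big(g,Y(g,C)\big)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The only $g_0$--minimal surfaces in $\{|t|\le1\}$ are the level sets of $t$. Hence, as $(g,C)\to(g_0,C_0)$, the cycles $mS\in\overline O$ that meet $C$ converge to $dC_0$. In particular, they stay away from $\partial O$.

Consider a sequence of such cycles with $S\ne C$. If $m=d$, then $S$ and $C$ are graphs over $C_0$. Their normalized difference converges to a non-zero Jacobi field with a zero, which is impossible because the Jacobi fields of $C_0$ are constant. So $m<d$, and $S$ converges to $C_0$ with multiplicity at least two. If $S$ were stable, the convergence would be smooth by Schoen's curvature estimate \cite{Sc}, and the embedded surface $S$ would be disconnected. Hence $S$ is unstable.

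Now let $(g,C)$ vary in $\clM^u$ near $(g_0,C_0)$. The condition of meeting $C$ is closed. It is also open for $S\ne C$, since by the strong maximum principle $S$ then has points on both sides of $C$. By Lemma \ref{lem_isolated}, the sets $Y(g,C)$ do not accumulate at $dC$. This proves (1), and shows that $\deg(g,Y(g,C))$ is locally constant. Any two points of $\clM^u$ close to $(g_0,C_0)$ can be joined by a short path in $\clM$, and \eqref{eqn_push} pushes this path to a nearby one in $\clM^u$. It therefore suffices to verify (2) for one pair $(g,C)$.

Consider the metrics that are given on $\{|t|\le1\}$ by $e^{2f(t)}q+dt^2$, where $f(t)=\epsilon(t^3-3\lambda t)$, the constant $\epsilon>0$ is small and fixed, and $\lambda$ is close to $0$. On a minimal surface in this region, we have $\Delta t=f'(t)(2-|\nabla t|^2)$. By the maximum principle, the region contains no minimal surface if $\lambda<0$, and only $C_0$ if $\lambda=0$. So $O$ is isolating for small $|\lambda|$, and the set of cycles in $O$ has degree zero.

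For small $\lambda>0$, the level set $C'=\{t=\sqrt\lambda\}$ is strongly stable, and $C=\{t=-\sqrt\lambda\}$ is non-degenerate of index one. On any minimal surface in the region, $f'\le0$ at the maximum of $t$ and $f'\ge0$ at the minimum of $t$. Thus the surface either equals $C'$ or meets $C$. By \eqref{eqn_W}, we get $0=\gen{d,C}-W(d,C)+\deg(g,Y(g,C))$.
\end{proof}

By Proposition \ref{prop_wall} and \eqref{eqn_W}, the difference $W(d,C)-\gen{d,C}$ is a linear combination of elements $W(m,S)$ with $m<d$. Hence the elements $W(d,C)$ form a second basis of $\Lambda$. Let $N_h$ be the composition of $\deg$ with the homomorphism that sends $W(1,S)$ to $1$ if $S$ has genus $h$, and sends all other elements of this basis to $0$. For $d\ge2$, Part (2) of the proposition shows that this homomorphism sends $\gen{d,C}$ to $-F_{d,h}(\gamma)$, where $\gamma$ is the genus of $C$ and
\begin{equation}\label{eqn_F}
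F_{d,h}(\gamma):=\#Y_h(g,C).
\end{equation}
In particular, the right-hand side of \eqref{eqn_F} is independent of $q$ and of $(g,C)$. It only involves the tubular neighborhood, so it depends on $d$, $h$ and $\gamma$ alone. For a bumpy metric, $\clZ_g$ is discrete by Lemma \ref{lem_isolated}. This proves \eqref{eqn_formula}, and it remains to evaluate \eqref{eqn_F}.

\subsection{Circle actions}
We evaluate \eqref{eqn_F} on symmetric metrics, by reducing to equivariant Morse theory in finite dimensions.

\begin{Lemma}\label{lem_reduction}
Suppose $S^1$ acts isometrically on an open subset $U$ of $(M,g)$. Let $Y$ be a compact open subset of $\clM_g$ consisting of surfaces in $U$. There exist a finite-dimensional invariant subspace $V\subset C_c^\infty(U)$ and an invariant smooth function $\Psi$ on an open subset of $V$ with the following property. For small $f\in V$, the solutions of $\nabla\Psi=-f$ correspond equivariantly to the minimal surfaces of $(1+f)g$ near $Y$. The correspondence preserves the negative spaces and the kernels of the Hessians, as representations of the stabilizers. The same $V$ works for all invariant metrics near $g$, and $\Psi$ depends continuously on the metric.
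\end{Lemma}

\begin{proof}
Give $V$ an invariant inner product, and define $m(S)\in V$ by $\langle m(S),v\rangle=\int_Sv$. Finite-dimensional invariant subspaces have dense union in $C^\infty_c(U)$, and $Y$ is compact. So we can choose $V$ such that for every $S\in Y$, the second variation of area is positive definite on the kernel of $dm_S$. For large $\kappa$, each $S\in Y$ is then a non-degenerate local minimum of
$$\mathcal A_y=\Area+\tfrac\kappa2|m-y|^2,\qquad\text{where } y=m(S).$$
By the implicit function theorem, $m$ is locally injective on $Y$, and after enlarging $V$ it is injective on $Y$. Hence for $y$ near $m(Y)$, the functional $\mathcal A_y$ has a unique critical point $S(y)$ near $Y$. Let $\Psi(y)=\mathcal A_y(S(y))$.

Consider the function $(S,y)\mapsto\mathcal A_y(S)+\langle f,y\rangle$. Its Hessian is positive definite in each of the two variables separately. Eliminating $S$ gives $\Psi(y)+\langle f,y\rangle$. Eliminating $y$ gives, up to a constant, $\Area(S)+\int_Sf$, which is the area for the metric $(1+f)g$. The statements follow.
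\end{proof}

Let $Y'$ be an open and closed subset of the set of invariant surfaces in $Y$. Define $\#_0Y'$ to be the Brouwer degree, near the corresponding critical points, of the gradient of $\Psi$ restricted to the fixed subspace of $V$. By Lemma \ref{lem_reduction} and Sard's theorem, it equals $\sum(-1)^{\ind_0S}$ after a generic invariant perturbation of the metric, where $\ind_0$ is the index on invariant variations. Hence $\#_0$ is independent of $V$, additive, and unchanged by deformations through invariant metrics.

\begin{Corollary}\label{cor_localization}
$\#Y=\#_0\{S\in Y\mid S\text{ is invariant}\}$.
\end{Corollary}

\begin{proof}
The number $\#Y$ is the Brouwer degree of $\nabla\Psi$. Approximate $\Psi$ by an invariant function with non-degenerate critical orbits \cite{Wa,BZ}. The critical circles contribute zero to the degree. The non-trivial irreducible real representations of $S^1$ have dimension two, so at a critical fixed point the index and the index on the fixed subspace have the same parity.
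\end{proof}

\subsection{Closed formulas in low genus}
Let $E_a$ be the ellipsoid $\{x_1^2/a^2+x_2^2+x_3^2+x_4^2=1\}$, and let $S^1$ act on it by rotating $(x_3,x_4)$. It contains the totally geodesic spheres $C=\{x_1=0\}$ and $\Pi=\{x_2=0\}$. An invariant embedded minimal surface is a sphere or a torus, and its image in the orbit space, called its \emph{profile}, is a geodesic for a weighted metric. By uniqueness for this equation, an invariant minimal surface other than $\Pi$ avoids the two fixed points on $\Pi$ and meets $\Pi$ transversely in circles. For $d\ge2$ and $h\in\{0,1\}$, let $R_{d,h}(a)$ be the set of those of genus $h$ that meet $\Pi$ in exactly $d$ circles.

\begin{Lemma}\label{lem_revolution}
For large $a$, we have $\#_0R_{d,0}(a)=2(-1)^d$. For all $a$, we have $\#_0R_{2,1}(a)=-1$, and $\#_0R_{d,1}(a)=0$ if $d\ge3$.
\end{Lemma}

\begin{proof}
The ellipsoids have positive Ricci curvature. By \cite{CS}, the embedded minimal surfaces of a given genus form a smoothly compact set when $a$ ranges over a compact interval. The number of circles is locally constant away from the surface $\Pi$. Hence $\#_0R_{d,1}(a)$ does not depend on $a$. By \cite{Br}, the only invariant embedded minimal torus in $E_1$ is $\{x_1^2+x_2^2=1/2\}$, which meets $\Pi$ in two circles. Its invariant eigenvalues are $2l^2-4$ for $l\in\bZ$. None of them is zero and three are negative, which gives the statements on tori.

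Let $\mu_0(a)<\mu_1(a)<\cdots$ be the invariant eigenvalues of the second variation of $\Pi$. By Sturm--Liouville theory, the eigenfunction of $\mu_l$ vanishes transversely on exactly $l$ circles and does not vanish at the fixed points. If invariant minimal spheres other than $\Pi$ converge to $\Pi$, then their normalized heights over $\Pi$ converge to an invariant Jacobi field. In that case $\mu_l=0$ for some $l$, and the spheres eventually meet $\Pi$ in $l$ circles.

Therefore $R_{d,0}(a)$ is a compact open family of invariant spheres where $\mu_d\neq0$, and so is $R_{d,0}(a)\cup\{\Pi\}$ where $\mu_{d-1}<0<\mu_{d+1}$. The expressions
$$\begin{cases}
\#_0R_{d,0}(a)&\text{if }\mu_d>0,\\
\#_0R_{d,0}(a)-2(-1)^d&\text{if }\mu_d<0,\\
\#_0\big(R_{d,0}(a)\cup\{\Pi\}\big)-(-1)^d&\text{if }\mu_{d-1}<0<\mu_{d+1}
\end{cases}$$
are locally constant, and their domains cover all values of $a$. They agree on the overlaps, where $\ind_0\Pi$ equals $d$ or $d+1$. So they define a constant function of $a$. For $a=1$, we have $\mu_d=d(d+1)-2>0$, and $R_{d,0}(1)$ is empty because all minimal spheres are great spheres \cite{Am}. Thus the constant is zero.

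As $a\to\infty$, the surface $\Pi$ converges locally to a totally geodesic cylinder in $S^2\times\bR$, whose second variation on invariant functions is given by the operator $-\partial_t^2-1$. Hence $\mu_d(a)<0$ for large $a$, and the lemma follows.
\end{proof}

As $a\to\infty$, the region $\{|x_1|\le1\}$ of $E_a$ converges to the product $S^2\times[-1,1]$, and $C$ is unstable for every $a$. So the sets $Y_h=Y_h(g,C)$ are defined for the metric $g$ of $E_a$ when $a$ is large.

\begin{Lemma}\label{lem_identify}
For $h\in\{0,1\}$ and large $a$, the set of invariant surfaces in $Y_h$ equals $R_{d,h}(a)$.
\end{Lemma}

\begin{proof}
Let $t=x_1$, and let $\theta\in[0,\pi]$ be the angle between $(x_2,x_3,x_4)$ and the $x_2$--axis, so that $\Pi=\{\theta=\pi/2\}$. As $a\to\infty$, the weighted metric on the orbit space converges locally to $\sin^2\theta\,(d\theta^2+dt^2)$. By Clairaut's relation, a geodesic of this metric is either horizontal, meaning that $t$ is constant, or complete with $t$ monotone and unbounded. A geodesic of the second kind either crosses the line $\theta=\pi/2$ transversely infinitely often, or is this line. The normal Jacobi fields of the line have infinitely many simple zeros.

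Let $a\to\infty$, and let $S_a\in Y_h$ be invariant. Then $S_a\to dC$, so the profiles converge to $\{t=0\}$. Over a compact interval in $(0,\pi)$ containing $\pi/2$, they must consist of nearly horizontal arcs. There are $d$ such arcs because the limit has multiplicity $d$. Hence $S_a\in R_{d,h}(a)$ for large $a$.

Conversely, let $a\to\infty$ and $S_a\in R_{d,h}(a)$. By Frankel's theorem \cite{Fr}, $S_a$ meets $C$, so it suffices to show that $S_a\to dC$. On compact subsets of $(0,\pi)\times\bR$, the tangent lines of the profiles become horizontal. Otherwise a subsequence would follow a geodesic of the second kind and cross $\theta=\pi/2$ more than $d$ times. Every nearly horizontal arc continues across $\theta=\pi/2$. After passing to a subsequence, the local Hausdorff limit of $S_a$ therefore consists of at most $d$ level sets of $t$ and a subset of the two axes $\theta=0,\pi$.

Suppose the limit contains a point of an axis, say $(\theta,t)=(0,t_0)$, that is not on one of these level sets. Then for large $a$, the function $\theta^2-\frac12(t-t_0)^2$ has a local maximum on $S_a$ near this point. This is impossible, because its Hessian has positive trace on every $2$--plane there. So the limit is a finite union of level sets. Since $S_a$ is connected and meets $C$, it converges to $C$ in the Hausdorff distance, with exactly $d$ sheets away from the axes.

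Finally, the first variation formula for the vector field $\nabla(\theta^2)$ bounds the area of $S_a\cap\{\theta\le\epsilon\}$ by a constant times $d\epsilon^2$ when $a$ is large. The same holds at the other axis. Hence $S_a\to dC$ as measures.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_formula}]
It remains to compute \eqref{eqn_F}. For $\gamma=0$ we use the metric of $E_a$ with $a$ large. There are no invariant surfaces of genus at least two, so the stated values follow from Corollary \ref{cor_localization} and Lemmas \ref{lem_revolution} and \ref{lem_identify}.

For $\gamma=1$, take $q$ flat, $g=e^{-\epsilon t^2}q+dt^2$ and $C=\{t=0\}$, and let $S^1$ act by translations. As $\epsilon\to0^+$, the profile of an invariant surface in $Y_h$ would be an embedded closed geodesic in a cylinder, converging smoothly to the $d$--fold cover of the core circle. This is impossible for $d\ge2$, so $F_{d,h}(1)=0$ by Corollary \ref{cor_localization}.

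For general $\gamma$, by (F3) a surface in $Y_h(g,C)$ contains $d$ disjoint copies of $C_0$ with finitely many disks removed, once $(g,C)$ is close enough to $(g_0,C_0)$. Hence $Y_h(g,C)$ is empty if $h<d\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_spheres}]
Embed $S^2\times[-1,1]$ in $S^3$, and extend the $g_k$ to a convergent sequence of metrics on $S^3$. Let $C_k$ be the given unstable spheres. By \eqref{eqn_F} and Theorem \ref{thm_formula}, we have $\#Y_0(g_k,C_k)=2(-1)^d\ne0$ for large $k$. So $Y_0(g_k,C_k)$ is non-empty, and its elements converge to $dC_0$ by Proposition \ref{prop_wall}.

In the ellipsoid, the region $\{|x_1|\le1\}$ converges to a product as $a_1\to\infty$. The sphere $\{x_1=0\}$ is totally geodesic, and it is unstable because the Ricci curvature is positive. The first part therefore applies. The spheres obtained for different values of $d$ have different areas when $a_1$ is large.
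\end{proof}

\begin{thebibliography}{GOR73}

\bibitem[All72]{Al} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972).

\bibitem[Alm66]{Am} F. J. Almgren, \emph{Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem}, Ann. of Math. \textbf{84} (1966).

\bibitem[Bag]{Ba} N. Bagherifard, \emph{Counting minimal tori in Riemannian manifolds}, preprint.

\bibitem[BP21]{BP} R. G. Bettiol and P. Piccione, \emph{Nonplanar minimal spheres in ellipsoids of revolution}, preprint (2021).

\bibitem[Bre13]{Br} S. Brendle, \emph{Embedded minimal tori in $S^3$ and the Lawson conjecture}, Acta Math. \textbf{211} (2013).

\bibitem[BS24]{BS} S. Bai and M. Swaminathan, \emph{Bifurcations of embedded curves and toward an extension of Taubes's Gromov invariant to Calabi--Yau 3-folds}, Duke Math. J. \textbf{173} (2024).

\bibitem[BT81]{BT} R. B\"ohme and A. J. Tromba, \emph{The index theorem for classical minimal surfaces}, Ann. of Math. \textbf{113} (1981).

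\bibitem[BZ20]{BZ} S. Bai and B. Zhang, \emph{Equivariant Cerf theory and perturbative $\mathrm{SU}(n)$ Casson invariants}, arXiv:2009.01118.

\bibitem[CS85]{CS} H. I. Choi and R. Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. \textbf{81} (1985).

\bibitem[CS25]{ChS} A. C.-P. Chu and D. Stern, \emph{Minimal surface doublings and electrostatics for Schr\"odinger operators}, preprint (2025).

\bibitem[CT99]{CT} J. Chen and G. Tian, \emph{Compactification of moduli space of harmonic mappings}, Comment. Math. Helv. \textbf{74} (1999).

\bibitem[Eft]{Ef} E. Eftekhary, \emph{Counting closed geodesics on Riemannian manifolds}, preprint.

\bibitem[EM08]{EM} N. Ejiri and M. Micallef, \emph{Comparison between second variation of area and second variation of energy of a minimal surface}, Adv. Calc. Var. \textbf{1} (2008).

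\bibitem[Fra66]{Fr} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. \textbf{83} (1966).

\bibitem[GG73]{GG} K. G\k{e}ba and A. Granas, \emph{Infinite dimensional cohomology theories}, J. Math. Pures Appl. \textbf{52} (1973).

\bibitem[GOR73]{GOR} R. D. Gulliver, R. Osserman and H. L. Royden, \emph{A theory of branched immersions of surfaces}, Amer. J. Math. \textbf{95} (1973).

\bibitem[HK19]{HK} R. Haslhofer and D. Ketover, \emph{Minimal 2-spheres in 3-spheres}, Duke Math. J. \textbf{168} (2019).

\bibitem[HW41]{HW} W. Hurewicz and H. Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

\bibitem[IP18]{IP} E.-N. Ionel and T. H. Parker, \emph{The Gopakumar--Vafa formula for symplectic manifolds}, Ann. of Math. \textbf{187} (2018).

\bibitem[Moo06]{Mo} J. D. Moore, \emph{Bumpy metrics and closed parametrized minimal surfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. \textbf{358} (2006).

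\bibitem[Muk70]{Mu} K. K. Mukherjea, \emph{The homotopy type of Fredholm manifolds}, Trans. Amer. Math. Soc. \textbf{149} (1970).

\bibitem[Par23]{Pa} J. Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.

\bibitem[Par96]{Pk} T. H. Parker, \emph{Bubble tree convergence for harmonic maps}, J. Differential Geom. \textbf{44} (1996).

\bibitem[Sch83]{Sc} R. Schoen, \emph{Estimates for stable minimal surfaces in three-dimensional manifolds}, Seminar on minimal submanifolds, Ann. of Math. Stud. 103, 1983.

\bibitem[SU81]{SU} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of 2-spheres}, Ann. of Math. \textbf{113} (1981).

\bibitem[Tau96]{Ta} C. H. Taubes, \emph{Counting pseudo-holomorphic submanifolds in dimension 4}, J. Differential Geom. \textbf{44} (1996).

\bibitem[TT78]{TT} F. Tomi and A. J. Tromba, \emph{Extreme curves bound embedded minimal surfaces of the type of the disc}, Math. Z. \textbf{158} (1978).

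\bibitem[TW20]{TW} C.-J. Tsai and M.-T. Wang, \emph{A strong stability condition on minimal submanifolds and its implications}, J. Reine Angew. Math. \textbf{764} (2020).

\bibitem[Was69]{Wa} A. G. Wasserman, \emph{Equivariant differential topology}, Topology \textbf{8} (1969).

\bibitem[Whi87]{Wh87} B. White, \emph{Curvature estimates and compactness theorems in 3-manifolds for surfaces that are stationary for parametric elliptic functionals}, Invent. Math. \textbf{88} (1987).

\bibitem[Whi91]{Wh91} B. White, \emph{The space of minimal submanifolds for varying Riemannian metrics}, Indiana Univ. Math. J. \textbf{40} (1991).

\bibitem[Whi26]{Wh26} B. White, \emph{Degree theory for minimal submanifolds}, arXiv:2612.16115.

\end{thebibliography}

\end{document}
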